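\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nt}[1]{\|#1\|_{\T}}

\begin{document}

\title[Optimal regularity for reducibility]{Optimal regularity for the reducibility of quasi-periodic cocycles and its spectral applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
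We determine how much smoothness Eliasson's reducibility theorem requires. Let the frequency have Diophantine exponent $\tau$. A $C^k$-small perturbation of a constant $SL(2,\R)$ cocycle is reducible for $k>2\tau$ if its rotation number is Diophantine with the same exponent, and for $k>3\tau$ if its rotation number is rational with respect to the frequency. In the H\"older--Zygmund scale the conjugacy loses $\tau$ and $3\tau$ derivatives respectively. Counterexamples, which include the endpoints, show that both thresholds and both losses are optimal. The best earlier threshold was $14\tau+2$. As applications we obtain, for $k>2\tau$, generic Cantor spectrum for Schr\"odinger operators with small potentials and pure point spectrum for their duals. For the latter the threshold is again optimal.
\end{abstract}

\maketitle

\section{Introduction}

We study the quasi-periodic Schr\"odinger operator on $\ell^2(\Z)$,
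\[
(H_{V,\alpha,\theta}x)_j=x_{j+1}+x_{j-1}+V(\theta+j\alpha)x_j,\qquad \theta\in\T^d,
\]
together with its Aubry dual, the long-range operator on $\ell^2(\Z^d)$,
\[
(\hat L_{V,\alpha,\varphi}x)_m=\sum_{n\in\Z^d}\hat V(n)x_{m-n}+2\cos2\pi(\varphi+\la m,\alpha\ra)\,x_m,\qquad\varphi\in\T .
\]
The frequency is always Diophantine. With $\nt{x}=\operatorname{dist}(x,\Z)$ and $|n|=\sum|n_i|$, this means that it lies in one of the sets
\[
\DC_d(\kappa,\tau)=\{\alpha\in\R^d:\ \nt{\la n,\alpha\ra}>\kappa|n|^{-\tau}\ \text{ for all } n\in\Z^d\setminus\{0\}\}.
\]
Necessarily $\tau\ge d$, and almost every $\alpha$ is Diophantine with every exponent $\tau>d$.

For small analytic $V$, both operators can be analyzed through Eliasson's reducibility theorem \cite{E}. Its known finitely differentiable versions need $k$ to be a large multiple of $\tau$. Our aim is to find the true requirement. We measure smoothness in the H\"older--Zygmund spaces $\Lambda^k$, $k>0$. If $k\notin\N$, then $\Lambda^k$ is the H\"older space $C^k$. If $k\in\N$, then $C^k\subset\Lambda^k\subset C^{k'}$ for all $k'<k$. In particular, all our positive results apply to $C^k$ data.

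\subsection{Cantor spectrum}
Let $\Sigma_V$ be the spectrum of $H_{V,\alpha,\theta}$, which does not depend on $\theta$.

\begin{Theorem}\label{cantor}
Let $\alpha\in\DC_d(\kappa,\tau)$ and let $k>2\tau$ be an integer. There is $\epsilon=\epsilon(\kappa,\tau,d,k)>0$ such that, for generic $V$ in the ball $\{\|V\|_{C^k}<\epsilon\}$, all gaps allowed by gap labeling are open and $\Sigma_V$ is a Cantor set.
\end{Theorem}

The analytic statement is due to Eliasson \cite{E} and Puig \cite{P}. Cai and Ge \cite{CG} proved it for $k\ge D_0\tau$, with $D_0$ a large constant. We do not claim that $2\tau$ is optimal here: Cantor spectrum is also generic in $C^0$, for different reasons \cite{ABD}.

\subsection{Pure point spectrum}
For the dual operator the threshold $2\tau$ is the right one.

\begin{Theorem}\label{pp}
Let $\alpha\in\DC_d(\kappa,\tau)$ and $k>2\tau$. There is $\epsilon=\epsilon(\kappa,\tau,d,k)>0$ such that, if $\|V\|_{\Lambda^k}\le\epsilon$, then for a.e.\ $\varphi$ the operator $\hat L_{V,\alpha,\varphi}$ has a basis of eigenfunctions, each of which is $O(|m|^{-s})$ for every $s<k-\tau$.

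On the other hand, for the arbitrarily $\Lambda^{k}$-small potentials of Theorem \ref{sharp}(b), where $k\le2\tau$, the operator $\hat L_{V,\alpha,\varphi}$ has continuous spectrum for every $\varphi$.
\end{Theorem}

The passage from reducibility to localization comes from \cite{AYZ,JK}. Pure point spectrum for $k\ge D_0\tau$ was obtained in \cite{CG}. At higher smoothness, semi-uniform and dynamical localization are known as well \cite{CG,CLSW}. We do not pursue these refinements.

\subsection{Reducibility}
A map $\A:\T^d\to SL(2,\R)$ defines the cocycle $(\theta,v)\mapsto(\theta+\alpha,\A(\theta)v)$, which we also call $\A$. The eigenvalue equation of $H_{V,\alpha,\theta}$ corresponds to
\[
S_E^V=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}=S_E^0\exp\begin{pmatrix}0&0\\V&0\end{pmatrix}.
\]
Write $g_\pm=g(\cdot\pm\alpha)$ and $B*\A=B_+\A B^{-1}$. We call $\A$ \emph{$\Lambda^s$-reducible} (or $C^0$-reducible) if $B*\A$ is constant for some $B:2\T^d\to SL(2,\R)$ of that class. The rotation number $\rho=\rho(\A)$ is \emph{rational} (with respect to $\alpha$) if $2\rho\in\la\Z^d,\alpha\ra+\Z$. It is \emph{Diophantine} if it lies in one of the sets
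\[
\DC_\alpha(\gamma,\sigma)=\{\rho:\ \nt{2\rho-\la n,\alpha\ra}\ge\gamma(1+|n|)^{-\sigma}\ \text{ for all }n\in\Z^d\},\qquad\gamma>0.
\]
Let $R_\phi$ denote the rotation by the angle $2\pi\phi$. Our main result is the following.

\begin{Theorem}\label{main}
Let $\alpha\in\DC_d(\kappa,\tau)$, $A\in SL(2,\R)$ and $k_0>2\tau$. There is $\epsilon=\epsilon(\kappa,\tau,d,k_0,\|A\|)>0$ with the following property. Let $k\ge k_0$, $f\in\Lambda^k(\T^d,sl(2,\R))$, $\|f\|_{\Lambda^{k_0}}\le\epsilon$, and put $\A=Ae^f$, $\rho=\rho(\A)$.
\begin{enumerate}
\item If $\rho\in\DC_\alpha(\gamma,\sigma)$ with $\tau\le\sigma<k$, then $B*\A=R_\rho$ for some $B\in\Lambda^{k-\sigma}(\T^d,SL(2,\R))$.
\item If $\rho$ is rational and $\A$ is not uniformly hyperbolic, then $B*\A=\pm\left(\begin{smallmatrix}1&g\\0&1\end{smallmatrix}\right)$ with $B,g\in\Lambda^{k-2\tau}$. If moreover $k>3\tau$, then $\A$ is $\Lambda^{k-3\tau}$-reducible.
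\item If $\A$ is uniformly hyperbolic, it is $\Lambda^{k-\tau}$-reducible. Otherwise its Lyapunov exponent is zero.
\end{enumerate}
\end{Theorem}

None of these exponents can be improved.

\begin{Theorem}\label{sharp}
Let $\alpha$ be Diophantine and $\tau\ge1$. Suppose that
\begin{equation}\label{exact}
\nt{\la n_i,\alpha\ra}\le C|n_i|^{-\tau}\quad\text{along a sequence with }|n_i|\to\infty .
\end{equation}
\begin{enumerate}
\item[(a)] For every $k\le3\tau$ there are arbitrarily $C^k$-small $V$ such that $\rho(S_2^V)=0$ and $S_2^V$ is not $C^0$-reducible. For every $k>2\tau$ there are arbitrarily $\Lambda^k$-small $V$ such that $\rho(S^V_2)=0$, the cocycle $S_2^V$ is not uniformly hyperbolic, it has no triangular form as in Theorem \ref{main}(2) of class $\Lambda^s$ with $s>k-2\tau$, and it is not $\Lambda^s$-reducible for any $s>\max(k-3\tau,0)$.
\item[(b)] Let $k<2\tau$, or let $k=2\tau$ and $\sup_i\log|n_{i+1}|/\log|n_i|<\infty$. There are arbitrarily $\Lambda^k$-small analytic $V$ such that $S_E^V$ has positive Lyapunov exponent for all $E$ in a neighborhood of $\max\Sigma_V$. Some of these cocycles have rotation number Diophantine with the same exponent as $\alpha$, and they are not $C^0$-reducible.
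\item[(c)] Let $\rho$ be Diophantine, with $\nt{2\rho-\la n,\alpha\ra}\le C|n|^{-\sigma}$ for infinitely many $n$. There are arbitrarily $\Lambda^k$-small $f$ such that $R_\rho e^f$ has rotation number $\rho$, is not $C^0$-reducible if $k\le\sigma$, and is not $\Lambda^s$-reducible for any $s>k-\sigma$ if $k>\sigma$. The last assertion also holds, for every $\rho$, with $\tau$ in place of $\sigma$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{rem1}
By Dirichlet's theorem, every Diophantine $\alpha$ satisfies \eqref{exact} with $\tau=d$ and with bounded ratios $\log|n_{i+1}|/\log|n_i|$. For $\tau>d$, choose $\alpha_1$ with continued fraction denominators $q_{i+1}\asymp q_i^\tau$. By the Borel--Cantelli lemma, almost every choice of the other coordinates gives $\alpha\in\DC_d(\kappa,\tau)$, for some $\kappa$, with the same two properties. Consequently the assertion of \cite{CG}, that $C^k$-small perturbations with rotation number rational or in $\DC_\alpha(\gamma,\tau)$ are reducible, holds for all frequencies of exponent $\tau$ \emph{if and only if $k>3\tau$}. For almost every $\alpha$ the two thresholds are $2d$ and $3d$.
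\end{Remark}

\begin{Remark}\label{rem2}
When $2\tau\in\N$, the endpoint example in (b) is small in $\Lambda^{2\tau}$ but need not be small in $C^{2\tau}$. For almost every $\alpha$ we also get examples that are small in $C^{2d}$. We do not decide whether Theorem \ref{main}(1) survives in the classical space $C^{2\tau}$ for special frequencies, for instance in $C^2$ for the golden mean.
\end{Remark}

Let us recall the earlier work. In the analytic category, reducibility for a large set of rotation numbers goes back to Dinaburg--Sinai \cite{DS} and Moser--P\"oschel \cite{MP}, and for all Diophantine or rational ones to Eliasson \cite{E}. Hou and You \cite{HY} later treated arbitrary frequencies for flows on $\T^2$. In finite smoothness, almost reducibility was proved by Chavaudret \cite{Ch} and made quantitative in \cite{CCYZ,Cai}. Cai and Ge \cite{CG} deduced reducibility for $k\ge D_0\tau$, with a conjugacy of class $C^{[k/400]}$. Cai, Lv and Wang \cite{CLW} reached $k>14\tau+2$ with a loss of about $10\tau+3$ derivatives. To our knowledge this is the best previous result; see the recent account in \cite{CGH}. In other directions, Argentieri and Fayad \cite{AF} obtained rotations-reducibility for all irrational $\alpha$ at high finite smoothness, and Wang and You \cite{WY} treated rough perturbations belonging to special Fourier algebras. On the negative side, generic continuous potentials have no absolutely continuous spectrum \cite{AD}. We know of no earlier counterexample near the thresholds.

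Our scheme uses the resonance removal of \cite{MP,E}, analytic smoothing \cite{Z}, and a small divisor estimate of R\"ussmann's type \cite{R}. It also rescales nearly parabolic constants, a device familiar from proofs of $\frac12$-H\"older continuity \cite{AJ,CCYZ}. The gain comes from rescaling at every resonant step, by just enough to balance two errors. At frequency $N$ the conjugacy then satisfies $|B|^2\le N^{k/2+o(1)}$, and the cocycle is $N^{-k/2+o(1)}$-close to a rotation. This beats the small divisors $N^{-\tau}$ exactly when $k>2\tau$. The Schr\"odinger counterexamples are built by prescribing the ground state, with two-scale expansions as in homogenization theory \cite{BLP}. Positivity of the exponent is obtained by complexifying the phase, following Herman \cite{H} and Sorets--Spencer \cite{SS}.

\subsection{Structure of this paper}
Section 2 collects standard facts. Theorem \ref{main} is proved in Section 3 and Theorem \ref{sharp} in Section 4. Section 5 contains the proofs of Theorems \ref{pp} and \ref{cantor}, except for a gap-opening lemma, which is in the Appendix.

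\section{Preliminaries}

We write $[g]$ for the mean of $g$, $\|g\|_0$ for its supremum on $\T^d$, and $|g|_h$ for its supremum on the strip $\max_i|\operatorname{Im}\theta_i|<h$. The matrix units are $e_{12}$ and $e_{21}$. The letters $C,c$ denote positive constants. For the facts in Sections 2.1, 2.2 and 2.4 see \cite{DF}.

\subsection{Hyperbolicity}
Let $\A^{(t)}$ be the $t$-th iterate of $\A$ and $\LE(\A)=\lim t^{-1}[\log\|\A^{(t)}\|]$ its Lyapunov exponent. Uniform hyperbolicity (UH) is an open condition among continuous $SL(2,\C)$ cocycles, and the invariant splitting depends holomorphically on the cocycle. The cocycle $S_E^V$ is UH if and only if $E\notin\Sigma_V$. For constant $X\in sl(2,\R)$, the cone criterion gives
\begin{equation}\label{cone}
X\text{ symmetric},\ \|X\|\le1,\ \|G\|_0<c\|X\|\quad\Longrightarrow\quad\pm e^Xe^G\text{ is UH}.
\end{equation}

\subsection{Rotation number and degree}
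The conjugacies that we construct are $\Z^d$-periodic up to sign. Such a $B$ is homotopic to $R_{\la m,\theta\ra/2}$ for a unique $m=\deg B\in\Z^d$, and it is $\Z^d$-periodic if $m=0$. The rotation number $\rho(\A)\in\T$ is continuous in $\A$ and invariant under conjugacies of degree $0$. It is rational and locally constant on UH cocycles. Moreover,
\begin{equation}\label{rot}
2\rho(B*\A)\equiv2\rho(\A)+\la\deg B,\alpha\ra\pmod 1,\qquad\nt{\rho(R_\phi e^G)-\phi}\le C\|G\|_0 .
\end{equation}
The function $E\mapsto\rho(S_E^V)\in[0,\frac12]$ is continuous, non-increasing and onto. It is locally constant precisely off $\Sigma_V$.

\subsection{Analytic approximation}
Fix an even function $\chi_0\in C_c^\infty(\{|x|<1\})$ equal to $1$ near $0$. Let $T_N$ multiply the $n$-th Fourier coefficient by $\chi_0(n/N)$. We use the norm
\[
\|g\|_{\Lambda^s}=\|g\|_0+\sup_{N\ge1}N^s\|g-T_Ng\|_0 .
\]
The following facts are classical \cite{Z,Tr}. The operators $T_N$ are uniformly bounded for each norm $|\cdot|_h$. Trigonometric polynomials of degree at most $N$ satisfy $|g|_{1/N}\le e^{2\pi}\|g\|_0$. The space $\Lambda^s$ is stable under products and under composition with smooth maps, and its elements satisfy $\hat g(n)=O(|n|^{-s})$. Finally,
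\begin{equation}\label{sum}
N_{i+1}\ge2N_i,\quad|g_i|_{1/N_i}\le\epsilon N_i^{-s}\quad\Longrightarrow\quad\Big\|\sum g_i\Big\|_{\Lambda^s}\le C\epsilon .
\end{equation}

For $\A=Ae^f$ with $\|f\|_0$ small, put $\A_N=Ae^{T_Nf}$ and $\A_\infty=\A$. Then for $N\le N'\le\infty$
\begin{equation}\label{appr}
\A_{N'}=\A_Ne^{\Phi},\qquad|\Phi|_{1/N'}\le KN^{-k},
\end{equation}
with any $K\ge C\|f\|_{\Lambda^k}$. Here $|\cdot|_{1/\infty}$ means $\|\cdot\|_0$. Since $\|B^{-1}\|=\|B\|$, passing from $B*\A_N$ to $B*\A_{N'}$ creates an error of size at most $K|B|_{1/N'}^2N^{-k}$.

\subsection{Aubry duality}
The spectrum of $\hat L_{V,\alpha,\varphi}$ is $\Sigma_V$. For $z\in L^2(\T^d)$, the equation $\hat L_{V,\alpha,\varphi}\hat z=E\hat z$ is equivalent to
\begin{equation}\label{bloch}
S_E^Vv=e^{2\pi i\varphi}v_+,\qquad v=(z,\ e^{-2\pi i\varphi}z_-)^T .
\end{equation}

\section{Full measure reducibility}

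In this section $\alpha\in\DC_d(\kappa,\tau)$ and $k>2\tau$. Unless stated otherwise, $C$ and $c$ depend only on $\kappa,\tau,d,k$.

\subsection{One step}
We begin with a small divisor estimate that has no loss of width and no dependence on the dimension.

\begin{Lemma}\label{div}
Let $0<\eta<\frac14$ and $\beta\in\R$. Let $g$ be a trigonometric polynomial whose frequencies satisfy $\nt{\la n,\alpha\ra-\beta}\ge\eta$. The solution of $e^{-2\pi i\beta}y_+-y=g$ with the same frequencies satisfies $|y|_h\le C\eta^{-1}|g|_h$ for all $h$.
\end{Lemma}

\begin{proof}
Choose $\omega\in C^1(\T)$ equal to $(e^{2\pi ix}-1)^{-1}$ for $\nt x\ge\eta$, with $|\omega|\le C/\eta$ and $|\omega'|\le C/\eta^2$ elsewhere. Splitting at $|l|=1/\eta$ and using Cauchy--Schwarz,
\[
\sum_l|\hat\omega(l)|\le C\big(\eta^{-1/2}\|\omega\|_{L^2}+\eta^{1/2}\|\omega'\|_{L^2}\big)\le C/\eta .
\]
The solution is $y=\sum_l\hat\omega(l)e^{-2\pi il\beta}g(\cdot+l\alpha)$.
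\end{proof}

Apply this to the pieces $(T_{2^{i+1}}-T_{2^i})g$ and use \eqref{sum}. We obtain:
\begin{equation}\label{coh}
\text{if $g\in\Lambda^s$ and $s>\tau$, then $\chi_+-\chi=g-[g]$ has a solution $\chi\in\Lambda^{s-\tau}$.}
\end{equation}

Write the elements of $sl(2,\R)$ as $tJ+\Omega(w)$, with $t\in\R$, $w\in\C$ and
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\Omega(w)=\begin{pmatrix}\operatorname{Re}w&\operatorname{Im}w\\\operatorname{Im}w&-\operatorname{Re}w\end{pmatrix}.
\]
Then $R_\phi\Omega(w)R_{-\phi}=\Omega(e^{4\pi i\phi}w)$. For real-analytic maps, $|tJ+\Omega(w)|_h$ is comparable to $|t|_h+|w|_h$.

Let $N\ge1$, $L\ge2$, $\phi\in\R$ and
\begin{equation}\label{eta}
0<\eta\le\tfrac12\kappa(2LN)^{-\tau}.
\end{equation}
A \emph{resonance} is an $n\in\Z^d$, possibly zero, with $|n|\le LN$ and $\nt{2\phi-\la n,\alpha\ra}<\eta$. By \eqref{eta} there is at most one. Let $\mathcal R$ be the space of maps $tJ+\Omega(ze^{2\pi i\la n,\theta\ra})$ with $t\in\R$, $z\in\C$, where $n$ is the resonance. If there is none, we require $z=0$.

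\begin{Lemma}\label{step}
There is $c_0>0$ with the following property. Let $M\in SL(2,\R)$, $\|M-R_\phi\|\le c_0\eta$ and $|F|_{1/N}\le\delta\le c_0\eta$. Then $e^Y*(Me^F)=Me^Ze^{F'}$, where $Z\in\mathcal R$ and
\[
|Y|_{1/N}\le C\delta/\eta,\qquad|Z|_{1/N}\le C\delta,\qquad|F'|_{1/(2N)}\le C(L^{-2k}+\delta/\eta)\delta .
\]
\end{Lemma}

\begin{proof}
The space of $sl(2,\R)$-valued trigonometric polynomials of degree at most $LN$ splits as $\mathcal R\oplus\mathcal N$, where $\mathcal N$ consists of the remaining modes of $t$ and $w$. The two projections have norm at most $C$, because a single Fourier mode is a weighted average of translates.

Put $\mathcal L_MY=M^{-1}Y_+M-Y$. The operator $\mathcal L_{R_\phi}$ acts by $(t,w)\mapsto(t_+-t,\,e^{-4\pi i\phi}w_+-w)$. It preserves $\mathcal N$, and by Lemma \ref{div} its inverse there has norm at most $C/\eta$. Also $\|\mathcal L_M-\mathcal L_{R_\phi}\|\le Cc_0\eta$. For small $c_0$, a Neumann series therefore gives $Y\in\mathcal N$ with $|Y|_{1/N}\le C\delta/\eta$ and
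\[
Z:=\mathcal L_MY+T_{LN}F\in\mathcal R .
\]
Since $Z$ is the projection to $\mathcal R$ of $(\mathcal L_M-\mathcal L_{R_\phi})Y+T_{LN}F$, both $Z$ and $W:=\mathcal L_MY$ are $O(\delta)$.

Now $e^Y*(Me^F)=Me^{Y+W}e^Fe^{-Y}$. The analytic function $\log(e^{Y+W}e^Fe^{-Y})-W-F$ of $(Y,W,F)$ has no linear terms and vanishes for $W=F=0$. Hence
\[
\log(e^{Y+W}e^Fe^{-Y})=Z+(F-T_{LN}F)+O(\delta^2/\eta).
\]
On each torus $\T^d+iy$ in the strip of width $1/(2N)$, Cauchy's estimates bound the $\Lambda^{2k}$ norm of $F$ by $CN^{2k}\delta$. So $|F-T_{LN}F|_{1/(2N)}\le CL^{-2k}\delta$.
\end{proof}

\begin{Lemma}\label{resc}
Let $X=tJ+\Omega(w)$ and $p\ge2$. There is $P\in SL(2,\R)$ with $\|P\|^2\le p$ such that $PXP^{-1}$ is antisymmetric, or symmetric, or of norm at most $3|w|/p$.
\end{Lemma}

\begin{proof}
After a rotation, $X=xe_{12}+ye_{21}$ with $|y|\le|x|$ and $|x+y|=2|w|$. We may assume $x\ne0$. Conjugation by $\diag(q^{-1/2},q^{1/2})$ replaces $(x,y)$ by $(x/q,qy)$. If $|x|\le p^2|y|$, take $q=|x/y|^{1/2}$. Otherwise $|x|\le3|w|$, and we take $q=p$.
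\end{proof}

\subsection{Almost reducibility}
Given $N_0$, put $L_j=\log N_j$ and $N_{j+1}=L_jN_j$. Then $L_j$ and $C^j$ are both $N_j^{o(1)}$. Consider the statement
\begin{equation}\tag{$\mathrm S_j$}
\begin{gathered}
B_j*\A_{N_j}=R_{\phi_j}e^{F_j},\qquad|B_j|^2_{1/N_j}\le b_j,\qquad|\deg B_j|\le2N_j,\\
|F_j|_{1/N_j}\le\delta_j:=Kb_jL_j^kN_j^{-k}.
\end{gathered}
\end{equation}
Put $\eta_j=L_j^{2k}\delta_j$. Step $j$ is \emph{resonant} if $\nt{2\phi_j-\la n_j,\alpha\ra}<\eta_j$ for some $|n_j|\le N_{j+1}$. At a non-resonant step we set $n_j=0$.

\begin{Proposition}\label{ar}
There is a constant $C_1$, and for each $a\in(\tau,k/2)$ there is $N_*=N_*(\kappa,\tau,d,k,a)$, such that the following holds. Suppose that $\A$ satisfies \eqref{appr} and is not UH, and that $(\mathrm S_0)$ holds with $N_0\ge N_*$ and $\delta_0\le N_0^{-a}$. Then $(\mathrm S_j)$ holds for all $j$, with $\delta_j\le N_j^{-a}$, $\deg B_{j+1}=\deg B_j-n_j$ and
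\begin{equation}\label{brec}
b_{j+1}=\begin{cases}C_1b_j&\text{at non-resonant steps},\\C_1L_j^{k/2}b_j&\text{at resonant steps}.\end{cases}
\end{equation}
\end{Proposition}

\begin{proof}
For large $N_*$, \eqref{brec} gives $\delta_{j+1}\le2C_1L_j^{-k/2}\delta_j\le L_j^{-a}\delta_j$. So $\delta_j\le N_j^{-a}$, and $\eta_j$ satisfies \eqref{eta} because $a>\tau$. Assume $(\mathrm S_j)$ and write $L=L_j$, $\delta=\delta_j$. Lemma \ref{step} with $M=R_{\phi_j}$ gives $Y=O(L^{-2k})$, $Z=O(\delta)$ and $F'=O(L^{-2k}\delta)$. Note that $Kb_jN_j^{-k}=L^{-k}\delta$. All norms below are taken on the strip of width $1/N_{j+1}$.

\textbf{Non-resonant step.} Here $R_{\phi_j}e^Z$ is a rotation. Put $B_{j+1}=e^YB_j$. By \eqref{appr} the new error is at most $CL^{-k}\delta$, while $\delta_{j+1}\ge C_1L^{-k}\delta$.

\textbf{Resonant step.} Let $Q=R_{-\la n_j,\theta\ra/2}$, so that $|Q|\le e^\pi$. Then $QZQ^{-1}$ is constant and
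\[
Q*(R_{\phi_j}e^Z)=R_{\phi_j-\la n_j,\alpha\ra/2}\,e^{QZQ^{-1}}=\pm e^X .
\]
Here $\|X\|\le C\eta_j$, and the symmetric part of $X$ is $O(\delta)$. Take $P$ from Lemma \ref{resc} with $p=L^{k/2}$, and put $X'=PXP^{-1}$ and $B_{j+1}=PQe^YB_j$. Then $|B_{j+1}|^2\le CL^{k/2}b_j$. By \eqref{appr}, both $B_{j+1}*\A_{N_{j+1}}$ and (on the real torus) $B_{j+1}*\A$ have the form $\pm e^{X'}e^G$ with
\[
|G|\le CL^{k/2}(L^{-2k}+L^{-k})\delta\le CL^{-k/2}\delta .
\]
If $X'$ is antisymmetric, $\pm e^{X'}$ is a rotation. Otherwise $\|X'\|\le CL^{-k/2}\delta$: in the symmetric case this follows from \eqref{cone}, since $\A$ is not UH, and in the remaining case from Lemma \ref{resc}. We then absorb $X'$ into the error. Since $\delta_{j+1}\ge C_1L^{-k/2}\delta$, we obtain $(\mathrm S_{j+1})$ if $C_1$ is large.
\end{proof}

We now start the proof of Theorem \ref{main}. Assume until Section \ref{uh} that $\A$ is not UH. Fix $a\in(\tau,k_0/2)$, let $N_0=N_*$ be given by the proposition for the exponent $k_0$, and put $\delta_0=N_0^{-a}$.

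If $A$ is hyperbolic, all nearby cocycles are UH. Otherwise a constant $P$ conjugates $A$ to a matrix as close as we like to a rotation. Take $B_0=P$ and $K=C\epsilon$, and define $b_0$ by the formula for $\delta_0$. For small $\epsilon$ we get $(\mathrm S_0)$. The same choices work in a neighborhood of $A$, so by compactness $\epsilon$ depends on $A$ only through its norm.

If $k>k_0$, we run the iteration with the exponent $k_0$ until $N_j$ is large, and then restart it with the exponent $k$ and the corresponding $K$. Keeping the value of $\delta_j$ only increases $b_j$, so this is allowed. Thus we may assume $(\mathrm S_j)$ for all $j$ with the exponent $k$. By \eqref{brec},
\begin{equation}\label{size}
1\le b_j\le N_j^{k/2+o(1)},\qquad\delta_j\le\eta_j\le N_j^{-k/2+o(1)}.
\end{equation}
Since $B_j*\A$ is $C\delta_j$-close to $R_{\phi_j}$, we have $\LE(\A)=0$. By \eqref{rot},
\begin{equation}\label{track}
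\nt{2\phi_j-2\rho-\la\deg B_j,\alpha\ra}\le C\delta_j .
\end{equation}

\subsection{Diophantine rotation number}
Let $\rho\in\DC_\alpha(\gamma,\sigma)$ with $\tau\le\sigma<k$.

\begin{Lemma}\label{finite}
Only finitely many steps are resonant. Hence $b_j=N_j^{o(1)}$ and $\delta_j=N_j^{-k+o(1)}$.
\end{Lemma}

\begin{proof}
By \eqref{track}, at a resonant step
\begin{equation}\label{res}
\nt{2\rho+\la\deg B_{j+1},\alpha\ra}\le2\eta_j .
\end{equation}
The left side never vanishes. So if there are infinitely many resonant steps, infinitely many of them have $n_j\ne0$. Let $i<j$ be two consecutive steps of this kind; below, $o(1)$ refers to $i\to\infty$. Write
\[
b_i=N_i^{\beta_i},\qquad b_j=N_j^{\beta_j},\qquad r=\nt{2\rho+\la\deg B_{i+1},\alpha\ra}=N_i^{-s}.
\]
By \eqref{res} and the condition on $\rho$,
\[
k-\beta_i-o(1)\le s\le\sigma+o(1).
\]
Since $\deg B_j=\deg B_{i+1}$, \eqref{res} at step $j$ gives $\kappa N_{j+1}^{-\tau}\le\nt{\la n_j,\alpha\ra}\le r+2\eta_j$. With \eqref{size} this yields
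\[
s\log N_i\le(\tau+o(1))\log N_j .
\]

Let $l$ be the last resonant step in $[i,j)$, and let $\Pi$ be the product of $L_{l'}^{k/2}$ over the resonant steps $l'\in[i,l)$. Since $(N_l/N_i)^k\ge\Pi^2$, \eqref{brec} gives $\delta_l\le\delta_i\Pi^{-1}N_j^{o(1)}$. But $r\le2\eta_l$ by \eqref{res}. Therefore $\Pi\le(\delta_i/r)N_j^{o(1)}$, and
\[
b_j=b_i\Pi N_j^{o(1)}\le N_i^{2\beta_i-k+s}N_j^{o(1)} .
\]
We have $2\beta_i-k+s\ge-o(1)$, $k-2\beta_i\ge-o(1)$ and $s\ge k/2-o(1)$. Hence
\[
\beta_j\le\frac{\tau}{s}(2\beta_i-k+s)+o(1)\le\tau-\frac\tau\sigma(k-2\beta_i)+o(1).
\]
The affine function $\beta-\tau+\frac\tau\sigma(k-2\beta)$ is positive at $\beta=0$ because $k>\sigma$, and at $\beta=k/2$ because $k>2\tau$. So for large $i$ the exponent $\beta_j$ is smaller than $\beta_i$ by a fixed amount. This cannot happen infinitely often, as all $\beta_j\ge0$.
\end{proof}

To get the exact loss we switch to geometric scales. Fix a large constant $L$ and $a\in(\sigma,k)$. Discard the earlier steps and relabel. By Lemma \ref{finite}, for arbitrarily large $N_0$ we have $|\deg B_0|\le2N_0$ and
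\begin{equation}\label{start}
B_0*\A_{N_0}=R_{\phi_0}e^{F_0},\quad|F_0|_{1/N_0}\le\delta_0:=N_0^{-a},\quad K|B_0|_{1/N_0}^2N_0^{-k}\le L^{-2k}\delta_0 .
\end{equation}
Put $N_i=L^iN_0$, $\delta_i=L^{-ik}\delta_0$ and $\eta_i=c'N_{i+1}^{-\sigma}$, with $c'=c'(\gamma,\kappa,\sigma)$ small. If $N_0$ is large, then $\sum\delta_i/\eta_i\le L^{-2k}$. We construct $B_i$, of the same degree as $B_0$, such that
\[
B_i*\A_{N_i}=R_{\phi_i}e^{F_i},\qquad|F_i|_{1/N_i}\le\delta_i,\qquad|B_i|_{1/N_i}\le2|B_0|_{1/N_0}.
\]
Given $B_i$, the estimate \eqref{track} holds again. So for $|n|\le N_{i+1}$,
\[
\nt{2\phi_i-\la n,\alpha\ra}\ge\gamma(4N_{i+1})^{-\sigma}-C\delta_i\ge\eta_i ,
\]
and there is no resonance. Apply Lemma \ref{step} and put $B_{i+1}=e^{Y_i}B_i$. By \eqref{appr} and \eqref{start}, the new error is at most $CL^{-2k}\delta_i\le\delta_{i+1}$. The bound on $B_{i+1}$ follows from $\sum|Y_i|\le CL^{-2k}$.

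Since $|B_{i+1}-B_i|_{1/N_i}=O(N_i^{\sigma-k})$, \eqref{sum} shows that $B_i\to B\in\Lambda^{k-\sigma}$. The cocycle $B*\A$ is a constant rotation. Multiplying $B$ by $R_{-\la\deg B,\theta\ra/2}$ makes its degree zero and proves Theorem \ref{main}(1).

\subsection{Rational rotation number}
Suppose that $2\rho+\la m,\alpha\ra\in\Z$, and return to the sequence of Proposition \ref{ar}. By \eqref{track}, every step with $j$ large is resonant, with $n_j=\deg B_j-m$. So eventually $\deg B_j=m$ and $\nt{2\phi_j}\le C\delta_j$. Fix $a\in(\tau,k/2)$. By \eqref{size} we can arrange \eqref{start} with $R_{\phi_0}=\pm I$, $\deg B_0=m$ and $N_0$ arbitrarily large. Changing the sign of $\A$ if necessary, we take $R_{\phi_0}=I$.

We choose a large $L$, then a large $T$, and then $N_0$. Put $N_i=L^iN_0$ and $\eta_i=\frac12\kappa(2N_{i+1})^{-\tau}$. We use Lemma \ref{step} with $\phi=0$, so that $\mathcal R$ consists of the constants. All conjugacies below have degree $m$. For these we have the following rigidity property:
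\begin{equation}\label{rigid}
B*\A=e^{xe_{12}+ye_{21}}e^G,\quad|y|\le|x|\le c\quad\Longrightarrow\quad|y|\le C\|G\|_0 .
\end{equation}
Indeed, if $y\ne0$, a diagonal conjugation makes $xe_{12}+ye_{21}$ symmetric or antisymmetric, of norm $|xy|^{1/2}$. It multiplies $\|G\|_0$ by at most $|x/y|^{1/2}$. If $\|G\|_0<c|y|$, then either $\A$ is UH by \eqref{cone}, or $2\rho(B*\A)\notin\Z$ by \eqref{rot}. Both are excluded.

\textbf{First stage.} Let $\delta_i=L^{-ik}\delta_0$ and $X_0=0$. As long as $\|X_i\|\le T\delta_i$, we iterate as in the Diophantine case, with $M=e^{X_i}$. This gives
\[
B_i*\A_{N_i}=e^{X_i}e^{F_i},\qquad|F_i|_{1/N_i}\le\delta_i,\qquad\|X_{i+1}-X_i\|\le C\delta_i ,
\]
and $|B_i|_{1/N_i}\le2|B_0|_{1/N_0}$. If this goes on forever, $B_i$ converges to some $B\in\Lambda^{k-\tau}$ with $B*\A=I$, and we are done.

Otherwise we reach an index with $T\delta_i<\|X_i\|\le(T+C)L^k\delta_i$. Rotate $X_i$ into the form $xe_{12}+ye_{21}$ with $|x|=\|X_i\|$. By \eqref{rigid}, $y=O(\delta_i)$, and we absorb it into the error. Call this index $0$, and enlarge $\delta_0$ by a constant factor. The last inequality of \eqref{start} still holds, and
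\[
B_0*\A_{N_0}=e^{x_0e_{12}}e^{F_0},\qquad|F_0|_{1/N_0}\le\delta_0,\qquad cT\delta_0\le|x_0|\le\tfrac12c_0\eta_0 .
\]

\textbf{Second stage.} Now let $\delta_i=L^{-i(k-\tau)}\delta_0$ and $P=\diag(L^{-\tau/2},L^{\tau/2})$. We show by induction that
\[
B_i*\A_{N_i}=e^{x_ie_{12}}e^{F_i},\qquad|F_i|_{1/N_i}\le\delta_i,\qquad\tfrac12\le L^{i\tau}x_i/x_0\le2,
\]
and that $|B_i|_{1/N_i}\le2L^{i\tau/2}|B_0|_{1/N_0}$. These bounds imply $|x_i|\le c_0\eta_i$ and $K|B_i|^2N_i^{-k}\le4L^{-2k}\delta_i$. They also imply
\[
\delta_i/\eta_i\le\varepsilon_i:=\delta_i/|x_i|\le CT^{-1}L^{-i(k-2\tau)} .
\]
We choose $T$ so that the sum of the right-hand sides is at most $L^{-2k}$.

Lemma \ref{step} produces the constant part $\exp(x_ie_{12}+O(\delta_i))$ and an error $O(L^{-2k}\delta_i)$. A rotation by an angle $O(\varepsilon_i)$ brings the exponent to the form $xe_{12}+ye_{21}$, with $x=x_i(1+O(\varepsilon_i))$ and $y=O(\delta_i)$. By \eqref{appr} and \eqref{rigid}, in fact $y=O(L^{-2k}\delta_i)$. Absorb $y$ into the error, pass to $\A_{N_{i+1}}$, and conjugate by $P$. Then $x_{i+1}=L^{-\tau}x$, the new error is at most $CL^{\tau-2k}\delta_i\le\delta_{i+1}$, and
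\[
B_{i+1}=P(I+\Delta_i)B_i,\qquad|\Delta_i|_{1/N_i}\le C\varepsilon_i .
\]
The induction closes because $\sum\varepsilon_i$ is small.

The matrices $U_i=L^{-i\tau/2}B_i$ are bounded and satisfy $U_{i+1}=\diag(L^{-\tau},1)(I+\Delta_i)U_i$. Their second rows $w_i$ therefore obey
\[
|w_{i+1}-w_i|_{1/N_i}=O(N_i^{2\tau-k}),
\]
and by \eqref{sum} they converge to some $w\in\Lambda^{k-2\tau}$. The row $wB_0^{-1}$ is within $C\sum\varepsilon_i<\frac12$ of $(0,1)$, so $w$ vanishes nowhere. In the limit, the second row of the conjugacy equation gives $w_+\A=w$.

Write $w=(w',w'')$, and let $B$ have the rows $(w'',-w')/\|w\|^2$ and $w$. Then $B\in\Lambda^{k-2\tau}$, $\det B=1$, and $B*\A=e^{ge_{12}}$ with $g\in\Lambda^{k-2\tau}(\T^d)$. If $k>3\tau$, take $\chi\in\Lambda^{k-3\tau}$ from \eqref{coh}. Then $e^{-\chi e_{12}}B$ conjugates $\A$ to $e^{[g]e_{12}}$. This proves Theorem \ref{main}(2).

\subsection{Uniformly hyperbolic cocycles}\label{uh}
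Let $\A$ be UH. As $N\to\infty$, the cocycles $\A_N(\cdot+iy)$ with $\max|y_i|<1/N$ tend uniformly to $\A$, because $f\in C^1$. So for large $N$ the projector $\Pi_N$ onto the unstable direction of $\A_N$, along the stable one, is holomorphic on that strip. By \eqref{appr}, $|\Pi_{2N}-\Pi_N|_{1/(2N)}=O(N^{-k})$. Thus the splitting of $\A$ is of class $\Lambda^k$, and $\A$ is $\Lambda^k$-conjugate to $\pm\diag(e^g,e^{-g})$ with $g\in\Lambda^k$. An application of \eqref{coh} completes the proof of Theorem \ref{main}.\qed

\section{Optimality}

In this section $\alpha\in\DC_d(\kappa_0,\tau_0)$, and constants may depend on $\alpha$, $\tau$ and $k$. Given $n$, we let $\xi\in(-\frac12,\frac12)$ be congruent to $\la n,\alpha\ra$ modulo $1$. We write $\xi_i$ when $n=n_i$.

\subsection{Prescribing the ground state}
For a continuous $u>0$ on $\T^d$ put
\[
V_u=2-\frac{u_++u_-}{u}.
\]
Then $u(\theta+j\alpha)$ is a bounded positive solution at the energy $2$. Hence $\max\Sigma_{V_u}=2$ and $\rho(S_2^{V_u})=0$. For another positive function $U$, a direct computation gives
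\begin{equation}\label{gst}
V_{Ug}=V_U-\frac{\mathcal Dg}{U^2g},\qquad\mathcal Dg=\zeta(g_+-g)-\zeta_-(g-g_-),\qquad\zeta=UU_+ .
\end{equation}
Call a positive analytic function $U$ \emph{$N$-tame} if $|U|_{1/N}\le N$ and $|1/U|_{1/N}\le N$. For a real weight $w$ put
\[
m(U,w)=[wU^2]\,[1/\zeta],\qquad m(U)=m(U,1).
\]
The number $m(U)$ is the effective mass at the edge of the spectrum. Let $G(x)=e^{\mu\cos2\pi x}$. This function and its derivatives are always evaluated at $x=\la n,\theta\ra$.

\begin{Lemma}\label{hom}
There is $D\ge20$ such that the following holds for large $N$. Let $U$ be $N$-tame, $|w|_{1/N}\le N$ and $[wU^2]\ge N^{-2}$. Let $|n|\ge N^D$, $|\xi|\le|n|^{-1/2}$ and $0<\mu\le\log^2|n|$. Then there is an analytic $u>0$ with
\[
\Big|\frac u{UG}-1\Big|_{1/|n|}\le\mu|\xi|^{1/2},\qquad\Big|V_u-V_U+\frac{\xi^2w}{m(U,w)}\frac{G''}G\Big|_{1/|n|}\le\mu|\xi|^{5/2}.
\]
In particular, if $w=1$,
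\begin{equation}\label{cost}
|V_u-V_U|_{1/|n|}\le C\xi^2\mu(1+\mu)/m(U).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\bar\zeta=[1/\zeta]^{-1}$, and solve $\zeta(1+\chi_{1,+}-\chi_1)=\bar\zeta$. The function
\[
h=\tfrac12(\zeta+\zeta_-)+\zeta\chi_{1,+}-\zeta_-\chi_{1,-}
\]
has mean $\bar\zeta$, and so does $wU^2/m(U,w)$. We can therefore solve $\mathcal D\chi_2=wU^2/m(U,w)-h$. To do so, first find $p$ with $p-p_-$ equal to the right side, normalized by $[p/\zeta]=0$, and then solve $\chi_{2,+}-\chi_2=p/\zeta$. The usual Fourier estimates bound $\chi_1$ and $\chi_2$, on the strip of width $1/(2N)$, by a fixed power of $N$.

Put $u=Ug$ with $g=G+\xi\chi_1G'+\xi^2\chi_2G''$. Expand $G(x\pm\xi)$, $G'(x\pm\xi)$ and $G''(x\pm\xi)$ in powers of $\xi$. In $\mathcal Dg$ the coefficient of $\xi G'$ is $\bar\zeta-\bar\zeta=0$, and that of $\xi^2G''$ is $h+\mathcal D\chi_2$. For $|\operatorname{Im}x|<1$, real $|t|\le|\xi|$ and $1\le l\le3$ we have $|G^{(l)}(x+t)|\le C\mu(1+\mu)^2|G(x)|$. So on the strip of width $1/|n|$,
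\[
\frac gG=1+O(\Theta\mu|\xi|),\qquad\frac{\mathcal Dg}{U^2g}=\frac{\xi^2w}{m(U,w)}\frac{G''}G+O(\Theta\mu|\xi|^3),
\]
where $\Theta$ is a fixed power of $N(1+\mu)$. If $D$ is large, then $\Theta|\xi|^{1/2}=o(1)$, and the two estimates follow from \eqref{gst}. For \eqref{cost}, use $m(U)\le N^4\le|\xi|^{-1/2}$ and
\begin{equation}\label{G2}
G''/G=4\pi^2(\mu^2\sin^22\pi x-\mu\cos2\pi x).\qedhere
\end{equation}
\end{proof}

\subsection{The threshold $3\tau$}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Let $k>2\tau$. We may assume that $n_i/|n_i|$ and $t_i=|\xi_i||n_i|^\tau$ converge. Starting from $U_1=1$, obtain $U_{i+1}$ from $U_i$ by Lemma \ref{hom}, with $n=n_i$, a weight $w_i$, and
\[
\mu_i=\epsilon_i\,m(U_i,w_i)\,|n_i|^{2\tau-k}.
\]
Here $0<\epsilon_i\le\epsilon$, and $w_i$ is a trigonometric polynomial depending only on the earlier steps, with $\|w_i\|_0\le2$ and $[w_i]=1$. We pass to a subsequence as we go, taking each $n_i$ so large that the terms $o(1)$ below are as small as we wish.

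All the $U_i$ then stay within $\frac1{10}$ of $1$, so $\frac13\le m(U_i,w_i)\le2$. They converge uniformly to some $u$, and we put $V=V_u$. By \eqref{G2}, on the strip of width $1/|n_i|$,
\begin{equation}\label{incr}
V_{U_{i+1}}-V_{U_i}=|n_i|^{-k}\big(4\pi^2\epsilon_it_i^2w_i\cos2\pi\la n_i,\theta\ra+o(1)\big).
\end{equation}
Hence $\|V\|_{\Lambda^k}\le C\epsilon$. On $\T^d$ we have $u=U_i(1+\mu_i\cos2\pi\la n_i,\theta\ra+o(\mu_i))$. So $\psi=1/(uu_+)$ satisfies
\[
\psi=\frac{1-2\mu_i\cos2\pi\la n_i,\theta\ra+o(\mu_i)}{U_iU_{i,+}} .
\]
Since $U_i$ is analytic, it follows that
\begin{equation}\label{four}
|\hat u(n_i)|\ge c\mu_i,\qquad|\hat\psi(n_i)|\ge c\mu_i,\qquad|\hat\psi(n_i+l)|\le C\mu_i\quad(|l|\le2|n_{i-1}|).
\end{equation}

The vector $v=(u,u_-)^T$ satisfies $S_2^Vv=v_+$. A second solution, $u(\theta+j\alpha)\sum_{0\le l<j}\psi(\theta+l\alpha)$, grows linearly. So every continuous $z$ with $S_2^Vz=\pm z_+$ is pointwise parallel to $v$, and by minimality it is a constant multiple of $v$. A triangular form of class $\Lambda^s$ provides such a $z\ne0$, namely the first column of $B^{-1}$. It thus forces $u\in\Lambda^s$.

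Suppose next that $B*S_2^V$ is constant, with $B$ continuous. The linear growth forces this constant to be parabolic, and we may take it to be $\pm e^{te_{12}}$. The first column of $B^{-1}$ is $bv$ for a constant $b\ne0$, and the sign is $+$. Let $(y,y')^T$ be the second column. The conjugacy equation gives $y=y'_++tbu$, and $\det B_+=1$ gives $b(u_+y'_+-uy_+)=1$. Hence $\chi=y/u$ solves
\[
\chi-\chi_+=\psi/b+tb .
\]
If $B\in\Lambda^s$, then $u$ and $\chi$ belong to $\Lambda^s$. By \eqref{four}, with $c$ now depending on $b$,
\begin{equation}\label{chi}
|\hat\chi(n_i)|\ge c\mu_i/|\xi_i|\ge c\epsilon_i|n_i|^{3\tau-k}.
\end{equation}
Take $w_i=1$ and $\epsilon_i=\epsilon$. Then \eqref{four} and \eqref{chi} prove the assertions about the loss of derivatives. For $k=3\tau$, \eqref{chi} contradicts the Riemann--Lebesgue lemma, so $S_2^V$ is not $C^0$-reducible. This settles all $k\le3\tau$, except for the classical norm when $k=3\tau\in\N$.

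In that case, divide the indices into consecutive blocks $I_p$ of length $16^p$, $p\ge1$. Put $\gamma_l=\cos(2\pi\la n_l,\theta\ra+k\pi/2)$, and for $i\in I_p$ take
\[
\epsilon_i=8^{-p}\epsilon,\qquad w_i=\operatorname{Re}\prod_{l\in I_p,\ l<i}\big(1+\sqrt{-1}\,4^{-p}\gamma_l\big).
\]
These products have mean $1$ and modulus at most $e^{1/2}$. The partial sums of $\sum_{i\in I_p}4^{-p}w_i\gamma_i$ are their imaginary parts, so they too are bounded by $e^{1/2}$. By \eqref{incr} and Cauchy's estimates,
\[
\partial^\beta(V_{U_{i+1}}-V_{U_i})=C_\beta\epsilon_iw_i\gamma_i+o(1)\qquad(|\beta|=k),
\]
with $C_\beta$ independent of $i$. The series of $k$-th derivatives therefore converges uniformly, and $\|V\|_{C^k}\le C\epsilon$.

Suppose again that a continuous $\chi$ exists. Since the divisors $\la l,\alpha\ra+\xi_i$ stay away from $\Z$ as $n_i$ grows, \eqref{four} gives
\[
\sum_i\ \sum_{0<|l|\le2|n_{i-1}|}|\hat\chi(n_i+l)|<\infty .
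\]
Integrate $\chi$ against the probability densities $\prod_{i\le j}(1+\cos(2\pi\la n_i,\theta\ra+x_i))$, with suitable phases $x_i$. We get $\sum|\hat\chi(n_i)|<\infty$. This contradicts \eqref{chi}, because $\sum\epsilon_i=\infty$.
\end{proof}

\subsection{The threshold $2\tau$}
When the ground state has tall, well separated peaks, a very small second harmonic makes the exponent positive.

\begin{Lemma}\label{pos}
For each $k>0$ there is $D_*$ with the following property. Let $N=|n|$ be large, $|\xi|\le N^{-1/2}$ and $\mu=D_*\log N$. Let $u=\tilde UG$, where $\tilde U$ is $N$-tame. Then there are $q\in\N$ and $0<\lambda\le q^{-k}/N$ such that $V=V_u+\lambda\cos2\pi q\theta_1$ satisfies $\LE(S_E^V)>0$ for $|E-2|\le2\lambda$.
\end{Lemma}

\begin{proof}
We have $|\xi|\ge N^{-\tau_0-1}$. By Dirichlet's theorem there is a positive multiple $q$ of $N^4$ with $q\le N^{\tau_0+7}$ and $\nt{q\alpha_1}\le|\xi|/N$. Put $\lambda=N^{-D_2}$ and $D_*=D_2+5$, where $D_2\ge k(\tau_0+7)+1$ is fixed below. Let $\Gamma(y)$ be the Lyapunov exponent of $S_E^V$ after $\theta_1$ is shifted by $iy/q$. By subharmonicity, $\Gamma$ is convex on $[0,2]$.

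Fix $y\in\{1,2\}$ and $\theta\in\T^d$. Let $u_j$ and $W_j$ be the values of $u$ and of $W=E-2-\lambda\cos2\pi q\theta_1$ along the shifted orbit of $\theta$. Let $G_j=G(x_j)$, where $x_j=\la n,\theta\ra+j\xi$. Since $q\ge N^4$, Cauchy's estimates give
\[
u_j=(1+o(1))\tilde U(\theta+j\alpha)G_j .
\]
Moreover $\lambda\le|W_j|\le C\lambda$. Given a solution $\psi$ of the eigenvalue equation, put $g_j=\psi_j/u_j$ and $p_j=u_{j-1}u_j(g_j-g_{j-1})$. This change of variables conjugates the cocycle to
\[
\binom{g_{j+1}}{p_{j+1}}=(I+r_je_{12})(I+v_je_{21})\binom{g_j}{p_j},\qquad r_j=\frac1{u_ju_{j+1}},\quad v_j=u_j^2W_j .
\]

Divide $\Z$ into blocks according to the integer nearest to $x_j$. Each block has $|\xi|^{-1}+O(1)$ points. On a block, $G_j$ first increases from $(1+o(1))e^{-\mu}$ to $(1+o(1))e^{\mu}$, and then decreases to $(1+o(1))e^{-\mu}$. By the choice of $q$, we also have $W_j=(1+o(1))W_*$ there, for a number $W_*$ depending on the block.

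Let $T$ be the transfer matrix of a block. Its entries are sums of monomials in which factors $v$ and $r$ alternate, in the order of their indices. A monomial with $t\ge1$ factors $v$ consists of a core $v_{i_1}r_{j_1}v_{i_2}\cdots r_{j_{t-1}}v_{i_t}$ and $\iota$ outer factors $r$. Here $\iota=0$ for $T_{21}$, $\iota=1$ for $T_{11}$ and $T_{22}$, and $\iota=2$ for $T_{12}$. The monomials with $t=0$ are the $1$ in $T_{11}$ and $T_{22}$, and the $r_j$ in $T_{12}$. Since $G_j$ is unimodal on the block,
\[
\frac{G_{i_1}\cdots G_{i_t}}{G_{j_1}\cdots G_{j_{t-1}}}\le\frac{\prod_sG_{i_s}}{\prod_s\min(G_{i_s},G_{i_{s+1}})}=\max_sG_{i_s}\le e^\mu .
\]
There are at most $(2/|\xi|)^{2t+1}$ monomials with a given $t$. For $t\ge1$, their moduli therefore add up to at most $(\lambda N^{D_1})^te^{(2+2\iota)\mu}$, where $D_1$ depends only on $\tau_0$. We take $D_2\ge2D_1+10$.

Each monomial with $t=1$ is $(1+o(1))W_*$ times a positive number. Placing $v$ in the middle of the block and the outer factors at its ends, we find one of modulus at least $c\lambda N^{-4}e^{(2+2\iota)\mu}$. So the terms with $t=1$ dominate. It follows that $T_{11}/T_{21}$ and $T_{22}/T_{21}$ have arguments $o(1)$, and that
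\[
|T_{21}|\le e^{2\mu},\qquad|T_{12}|\le e^{6\mu},\qquad e^{3\mu}\le|T_{11}|,|T_{22}|\le e^{4\mu}.
\]
After conjugation by $\diag(e^{-\mu},e^\mu)$, every such $T$ has norm at most $2e^{4\mu}$. Hence $\Gamma(2)\le|\xi|(4\mu+\log2)$.

For a lower bound, let $z=g/p$ satisfy $\operatorname{Re}z\ge0$. The matrix $T$ multiplies $p$ by $T_{21}z+T_{22}$, and
\[
|T_{21}z+T_{22}|\ge|T_{21}|\operatorname{Re}(T_{22}/T_{21})\ge\tfrac12|T_{22}| .
\]
Since $\det T=1$, the image of $z$ is
\[
\frac{T_{11}}{T_{21}}-\frac1{T_{21}(T_{21}z+T_{22})},
\]
which again has non-negative real part. Hence $\Gamma(1)\ge|\xi|(3\mu-\log2)$. By convexity,
\[
\Gamma(0)\ge2\Gamma(1)-\Gamma(2)\ge|\xi|(2\mu-3\log2)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Let $k<2\tau$. Apply Lemma \ref{hom} with $U=w=1$, $n=n_i$ for a large $i$, and $\mu=D_*\log|n|$. By \eqref{cost},
\[
|V_u|_{1/|n|}\le C\xi^2\log^2|n|=o(|n|^{-k}),
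\]
so Lemma \ref{pos} gives an arbitrarily $C^k$-small $V$. For almost every $\alpha$, the Khintchine--Groshev theorem gives $\liminf|n|^d\log|n|\,\nt{\la n,\alpha\ra}=0$. The same argument then works in $C^{2d}$, as claimed in Remark \ref{rem2}.

For $k=2\tau$ we compensate the logarithm by first making the effective mass large. After passing to a subsequence,
\[
|n_{i-1}|^D\le|n_i|\le|n_{i-1}|^{D'}\qquad(i\ge1),
\]
with $D'$ fixed and $|n_0|$ as large as we wish. Fix $\mu_*$ with $1+\mu_*^2=(D')^3$, and let $\epsilon>0$ be small. Starting from $U_1=1$, obtain $U_{i+1}$ from Lemma \ref{hom} with $w=1$, $N=|n_{i-1}|$, $n=n_i$ and
\[
\mu_i=\epsilon\ \text{ if }\ m(U_i)<\mu_*^2/\epsilon,\qquad\mu_i=\mu_*\ \text{ otherwise}.
\]
Then $U_{i+1}$ is $|n_i|$-tame. The Fourier coefficients of $U_i^2$ and $1/(U_iU_{i,+})$ at the frequency $ln_i$, $l\ne0$, are at most $N^2e^{-2\pi|l||n_i|/N}$. Also $[G^{\pm2}]\ge1+\mu_i^2$. So if $|n_0|$ is large in terms of $\epsilon$, then for all $i$
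\[
m(U_{i+1})=(1+o(1))[G^2][G^{-2}]\,m(U_i)\ge(1+\mu_i^2)\,m(U_i).
\]
By \eqref{cost}, each step changes the potential by at most $C\epsilon|n_i|^{-2\tau}$ on the strip of width $1/|n_i|$.

Eventually $\mu_i=\mu_*$, and $m(U_i)$ is then multiplied by at least $(D')^3$ at each step. As $\log|n_i|\le(D')^i\log|n_0|$, we reach an $i$ with $m(U_i)\ge\epsilon^{-1}(D_*\log|n_i|)^2$. At that step we use $\mu=D_*\log|n_i|$ instead, at the same cost, and stop. By \eqref{sum}, the resulting $u$ has $\|V_u\|_{\Lambda^{2\tau}}\le C\epsilon$, and Lemma \ref{pos} applies to it.

In both cases $|\max\Sigma_V-2|\le\lambda$. So the exponent is positive on a neighborhood of $\max\Sigma_V$, and there $\rho(S_E^V)$ takes all small positive values. The numbers $\rho$ with $4\rho\equiv\la m,\alpha\ra\pmod 1$ for some $m\notin2\Z^d$ are dense, and each lies in some $\DC_\alpha(\gamma,\tau_0)$. The corresponding cocycles are not UH and have positive exponent, so they are not reducible.
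\end{proof}

\subsection{The exponent of the rotation number}

\begin{proof}[Proof of Theorem \ref{sharp}(c)]
Choose a rapidly growing sequence with $\nt{2\rho-\la n_i,\alpha\ra}\le C|n_i|^{-\sigma}$. Put
\[
Y_i=a_i\Omega(e^{2\pi i\la n_i,\theta\ra}),\qquad Z_1=I,\qquad Z_{i+1}=Z_ie^{Y_i},\qquad\mathcal B_i=Z_i*R_\rho ,
\]
where $|a_i|\le\epsilon$. On the strip of width $1/|n_i|$ we have $R_{-\rho}Y_{i,+}R_\rho-Y_i=O(|a_i||n_i|^{-\sigma})$. Hence
\[
|\mathcal B_{i+1}-\mathcal B_i|_{1/|n_i|}\le C|a_i|\,\|Z_i\|_0^2\,|n_i|^{-\sigma}.
\]
For each of the two choices of $a_i$ below, $\mathcal B_i$ converges to a cocycle $\mathcal B$ with $\|\mathcal B-R_\rho\|_{\Lambda^k}\le C\epsilon$ and $\rho(\mathcal B)=\rho$.

If $k>\sigma$, take $a_i=\epsilon|n_i|^{\sigma-k}$. Then $Z_i\to Z$ uniformly and $\|\hat Z(n_i)\|\ge ca_i$, so $Z\notin\Lambda^s$ for $s>k-\sigma$. Suppose that $B*\mathcal B=M$ is constant. Then $P=BZ$ satisfies $P_+=MPR_{-\rho}$. The linear map $X\mapsto MXR_{-\rho}$ has at most four eigenvalues, so $P$ is a trigonometric polynomial on $2\T^d$. Thus $B\notin\Lambda^s$. To replace $\sigma$ by $\tau$, use $Y_i=a_i\cos(2\pi\la n_i,\theta\ra)J$, with $n_i$ from \eqref{exact}.

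If $k\le\sigma$, take $a_i=\pm\epsilon\|Z_i\|_0^{-2}$. Choose the signs so that the partial sums of $\sum a_i$ stay in $[-1,1]$; then $\|Z_i(0)\|\le e$. Near a maximum point of $\|Z_i\|$, the expanding direction of $e^{Y_i}$ takes all values. So $\|Z_{i+1}\|_0\ge e^{|a_i|/2}\|Z_i\|_0$ if $n_i$ is large, and this forces $\|Z_i\|_0\to\infty$. By minimality, $\|\mathcal B_i^{(t)}(0)\|\ge\|Z_i\|_0/3$ for some $t$. If $n_i,n_{i+1},\dots$ are large enough, the same holds for $\mathcal B$ with $4$ in place of $3$. Thus $\mathcal B$ has unbounded iterates. But a reducible cocycle whose rotation number is not rational is conjugate to a rotation, and so has bounded iterates.
\end{proof}

\section{Spectral applications}

\subsection{Pure point spectrum of the dual operator}

\begin{proof}[Proof of Theorem \ref{pp}]
Write $\hat L_\varphi=\hat L_{V,\alpha,\varphi}$. Almost every $\varphi$ is Diophantine with every exponent $\sigma>\tau$. For such $\varphi$, let $E(\varphi)$ be the unique energy with rotation number $\nt\varphi$. Theorem \ref{main}(1) gives $B\in\Lambda^{k-\sigma}(\T^d)$ with $B*S^V_{E(\varphi)}=R_{\pm\varphi}$. Applying $B^{-1}$ to an eigenvector of this rotation, we solve \eqref{bloch}. So $\hat L_\varphi$ has an eigenfunction with eigenvalue $E(\varphi)$ that is $O(|m|^{\sigma-k})$.

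For completeness we use the argument of Jitomirskaya and Kachkovskiy \cite{JK}. Let $P_m(\varphi)$ be the spectral projection of $\hat L_\varphi$ at $E(\varphi+\la m,\alpha\ra)$. It depends measurably on $\varphi$. These energies are distinct, so the projections are orthogonal. Translation by $m$ intertwines $\hat L_\varphi$ and $\hat L_{\varphi+\la m,\alpha\ra}$. Hence, for each $l\in\Z^d$,
\[
1\ge\int_\T\sum_m\la\delta_l,P_m(\varphi)\delta_l\ra\,d\varphi=\int_\T\sum_m\la\delta_{l-m},P_0(\varphi)\delta_{l-m}\ra\,d\varphi=\int_\T\operatorname{tr}P_0(\varphi)\,d\varphi\ge1 .
\]
So for a.e.\ $\varphi$ all the $P_m(\varphi)$ have rank one and $\sum_mP_m(\varphi)=I$. This proves the first assertion.

For the second, let $E$ be an eigenvalue of $\hat L_\varphi$. By \eqref{bloch} there is a measurable $v$, non-zero a.e.\ by ergodicity, with $\|(S_E^V)^{(t)}(\theta)v(\theta)\|=\|v(\theta+t\alpha)\|$. Poincar\'e recurrence and Oseledets' theorem give $\LE(S_E^V)=0$. So in Theorem \ref{sharp}(b) there is no eigenvalue near the point $\max\Sigma_V$ of the spectrum.
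\end{proof}

\subsection{Generic Cantor spectrum}

\begin{proof}[Proof of Theorem \ref{cantor}]
Let $\rho_0\in(0,\frac12)$ be rational with respect to $\alpha$. Consider the potentials in the ball for which some $S_E^V$ is UH with rotation number $\rho_0$. They form an open set, and we show that it is dense.

Let $V$ be a $C^\infty$ potential in the ball, and choose $E$ with $\rho(S_E^V)=\rho_0$. If $S_E^V$ is not UH, apply Theorem \ref{main}(2) with $k_0=k$ and a very large second exponent. We find that $S_E^V$ is reducible to $\pm e^{te_{12}}$ by a conjugacy of arbitrarily high finite smoothness. Lemma \ref{mp} then opens the gap by an arbitrarily small smooth perturbation.

By Baire's theorem, all these gaps are open for generic $V$. Their labels $\rho_0$ are dense, so $\Sigma_V$ contains no interval. It has no isolated points either, so it is a Cantor set.
\end{proof}

\section{Appendix}

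We include the form of the Moser--P\"oschel argument \cite{MP,P,CG} used above.

\begin{Lemma}\label{mp}
Let $\alpha\in\DC_d(\kappa,\tau)$. Suppose that $Z^{-1}*S_E^V=M=\pm e^{te_{12}}$, with $Z\in\Lambda^s$ periodic up to sign and $s>3\tau$. There is $W\in C^\infty(\T^d,\R)$ such that, for small $\epsilon>0$, the cocycle $S_E^{V+\epsilon W}$ is UH and has the same rotation number as $S_E^V$.
\end{Lemma}

\begin{proof}
Let $(z_1,z_2)$ be the first row of $Z$. Then $Z^{-1}*S_E^{V+\epsilon W}=Me^{\epsilon WQ}$, where
\[
Q=\begin{pmatrix}-z_1z_2&-z_2^2\\z_1^2&z_1z_2\end{pmatrix}.
\]
The equation $M^{-1}Y_+M-Y=[WQ]-WQ$ is a triangular system of three scalar equations, so by \eqref{coh} it has a continuous solution. Conjugation by $e^{\epsilon Y}$ gives $M\exp(\epsilon[WQ]+O(\epsilon^2))$.

If $t\ne0$, take $W=\operatorname{sign}t$ and conjugate by $\diag(\epsilon^{1/4},\epsilon^{-1/4})$. This gives $\pm\exp(\sqrt\epsilon X+O(\epsilon))$, where $X=te_{12}+[Wz_1^2]e_{21}$ has negative determinant.

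If $t=0$, the second row of $Z$ is $\pm(z_1,z_2)_-$. Let $W$ approximate the difference of the Dirac masses at $0$ and $-\alpha$. Then $\det[WQ]$ is close to $-(\det Z(0))^2=-1$.

In both cases the leading matrix is conjugate to a non-zero symmetric one, and \eqref{cone} gives uniform hyperbolicity. The conjugated cocycle has $2\rho\in\Z$, so by \eqref{rot} and continuity the rotation number is unchanged.
\end{proof}

\end{document}
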